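\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bR}{\mathbf{R}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\ord}{ord}
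\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Witt vector cohomology and rationality of splinters]{Vanishing for maps of Witt vector cohomology and the rationality of splinters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In characteristic $0$, derived splinters have rational singularities. In positive and mixed characteristic the known arguments give only pseudo-rationality, because Grauert--Riemenschneider vanishing fails from dimension three on. We prove that three-dimensional $F$-rational rings, and three-dimensional splinters of positive or mixed characteristic, have rational singularities. We also prove that a four-dimensional Cohen--Macaulay singularity of klt type, for instance a strongly $F$-regular one, is rational provided it has a log resolution. Both results come from one vanishing theorem, valid in all dimensions $\geq 3$ and over any residue field of characteristic $p$: on a log resolution $Y$ with closed fibre $E$, the map $H^2_E(Y,W_n\cO_Y)\to H^2_E(Y,\cO_Y)$ is zero for $n\gg0$.
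\end{abstract}
\maketitle

\section{Introduction}

Kov\'acs and Bhatt showed that rational singularities can be recognized by a splitting condition:

\begin{theorem}[{\it cf.} \cite{Kov00} and Theorem 2.12 in \cite{Bha12}]
\label{thm:KB}
A variety $X$ over a field of characteristic $0$ has rational singularities if and only if it is a derived splinter, that is, $\cO_X\to\bR f_*\cO_Z$ splits for all proper surjective maps $f\colon Z\to X$.
\end{theorem}

Ma connected this condition with the homological conjectures \cite{Ma18}. He proved that, for local domains essentially of finite type over a field, being a derived splinter is equivalent to the vanishing conditions for maps of Tor, and that in characteristic $p>0$ the analogous conditions for local cohomology characterize $F$-rationality. One would like to know that these rings have rational singularities outside characteristic $0$ as well, meaning that $R^i\pi_*\cO_Y=0$ for $i>0$ on a resolution $\pi\colon Y\to X$. The available theorems stop at the weaker conclusion of pseudo-rationality in the sense of Lipman and Teissier \cite{LT81}. This is the case for Smith's theorem on $F$-rational rings \cite{Smi97}, for \cite[Section 3]{Ma18}, and for the mixed characteristic results of Heitmann--Ma \cite{HM18} and Ma--Schwede \cite{MS21}.

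What is missing is Grauert--Riemenschneider vanishing, $R^i\pi_*\omega_Y=0$ for $i>0$. It holds for surfaces \cite{Lip78}, but it fails in dimension three, for cones over the surfaces of \cite{Ray78} and even for terminal singularities \cite{Tot24}. General rationality statements were announced in \cite{Kov17}, but the later papers \cite{Bau25,BKR25} treat them as unproved. Here is what has been established. Klt threefolds are rational in characteristic $p>5$, by the minimal model program \cite{HW19,ABL22,BK23}. Ishii and Yoshida proved vanishing results for $R^1\pi_*\cO_Y$ \cite{IY}. Baudin, Kawakami and R\"osler proved that Cohen--Macaulay threefolds of klt type are rational \cite{BKR25}; see \cite{Aji25,Kaw26} for related results on threefolds. These theorems do not cover $F$-rational rings, which need not even be log canonical. For $F$-rational threefolds over a perfect field, Baudin proved Witt-rationality and the nilpotence of Frobenius on $R^i\pi_*\cO_Y$, and he raised the problem of proving rationality itself \cite[Section 1.2]{Bau25}.

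Our first theorem solves this problem, together with its mixed characteristic analogue. We write $0^+_{H^d_\m(R)}$ for the kernel of $H^d_\m(R)\to H^d_\m(R^+)$.

\begin{theorem}[=Theorem \ref{thm:dim3}]
\label{intro:dim3}
Let $(R,\m)$ be a three-dimensional local domain of positive or mixed characteristic. If $R$ is Cohen--Macaulay and $0^+_{H^3_\m(R)}=0$, then $R$ has rational singularities. This applies in each of the following cases:
\begin{enumerate}
\item $R$ is $F$-rational.
\item $R$ is a splinter, e.g., a derived splinter or a pure subring of a regular ring.
\item $R$ satisfies the vanishing conditions for maps of Tor, or for maps of local cohomology.
\end{enumerate}
\end{theorem}

In fact we prove Grauert--Riemenschneider vanishing for every normal threefold on which $0^+_{H^3_\m(R)}$ is no larger than a resolution forces it to be (Theorem \ref{thm:GR}). Our second theorem takes the result of Baudin, Kawakami and R\"osler from dimension three to dimension four.

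\begin{theorem}[=Theorem \ref{thm:dim4}]
\label{intro:dim4}
Let $R$ be a four-dimensional Cohen--Macaulay local domain of klt type, of positive or mixed characteristic, and let $\pi\colon Y\to\Spec R$ be a log resolution. Then $R^i\pi_*\cO_Y=R^i\pi_*\omega_Y=0$ for all $i>0$. This applies to $F$-finite strongly $F$-regular rings and to $\bQ$-Gorenstein splinters.
\end{theorem}

Neither theorem restricts the residue characteristic, and neither proof uses the minimal model program. Log resolutions (Definition \ref{def:res}) exist in dimension three, but in dimension four their existence is a hypothesis. We do not settle whether splinters, or strongly $F$-regular rings, are rational in all dimensions.

In both theorems the obstruction is the module $H^2_E(Y,\cO_Y)$, where $E$ is the closed fibre. This module is often nonzero. In the spirit of \cite{Ma18}, we prove that a {\it map} into it always vanishes.

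\begin{theorem}[=Theorem \ref{thm:key}]
Let $Y$ be a log resolution of a normal local domain of dimension $\geq3$ and residue characteristic $p>0$. Then $H^2_E(Y,W_n\cO_Y)\to H^2_E(Y,\cO_Y)$ is zero for $n\gg0$.
\end{theorem}

The hypotheses of Theorems \ref{intro:dim3} and \ref{intro:dim4} force the same map to be surjective. Witt vectors were brought into this problem by Baudin \cite{Bau25}, whose vanishing theorem holds after inverting $p$ and rests on rigid cohomology. Ours concerns a single cohomological degree, but it is integral. Frobenius is used only on the components of the closed fibre, which is why the proof also works in mixed characteristic.

Section 2 collects definitions and the results we quote. In Section 3 we use plus closure to lift local cohomology classes to Witt vectors. In Section 4 we prove a Kodaira type vanishing theorem for $H^1$ of truncated Witt vectors, and apply it to the filtration by pole order on $Y$. Section 5 contains the main results. The following conventions are in force unless we say otherwise:
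\begin{enumerate}
\item $(R,\m)$ is an excellent local domain of dimension $d$ that is a quotient of a regular ring, and $X=\Spec R$.
\item The field $R/\m$ has characteristic $p>0$. It need not be perfect or $F$-finite, and $R$ may have characteristic $p$ or $0$.
\end{enumerate}

\section{Definitions and Preliminaries}

For a domain $A$, we denote by $A^+$ its integral closure in an algebraic closure of its fraction field. The ring $R$ is a {\it splinter} if it is a direct summand of each of its module-finite extensions, or equivalently if $R\to R^+$ is pure. Derived splinters are splinters. We refer to \cite[Section 2]{Ma18} for $F$-rationality and for the two vanishing conditions. We will use the following theorem of Hochster--Huneke in characteristic $p$ and of Bhatt in mixed characteristic.

\begin{theorem}[\cite{HH92}, {\cite[Theorem 5.1]{Bha20}}]
\label{thm:plus}
If $(A,\n)$ is an excellent local domain of residue characteristic $p>0$, then $H^i_\n(A^+)=0$ for $i<\dim A$.
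\end{theorem}

For a proper birational map $\pi\colon Y\to X$ from an integral scheme, we always write $E=\pi^{-1}(\m)$. By the dimension formula, the local rings of $Y$ at closed points have dimension $d$.

\begin{definition}
\label{def:res}
Assume that $R$ is normal. A {\it resolution} is a proper birational map $\pi\colon Y\to X$ with $Y$ regular and integral. It is a {\it log resolution} if there is an effective divisor $D$ on $Y$ such that $\Supp D$ has simple normal crossings, $E\subseteq\Supp D$, and $-D$ is ample. We say $R$ has {\it rational singularities} if it is Cohen--Macaulay, it has a resolution, and $\cO_X\cong\bR\pi_*\cO_Y$ for every resolution.
\end{definition}

A log resolution is projective, and it is the blow-up of the ideal $H^0(Y,\cO_Y(-ND))$ of $R$ for sufficiently divisible $N$.

\begin{lemma}
\label{lem:res}
Let $R$ be normal of dimension at most three. Then every proper birational map to $X$ from an integral scheme is dominated by a log resolution. The complex $\bR\pi_*\cO_Y$, with its map from $\cO_X$, does not depend on the resolution.
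\end{lemma}
\begin{proof}
By Chow's lemma and the theorem of Cossart--Piltant \cite{CP19}, in the projective form given in \cite[Section 2.3]{BMP}, the map is dominated by a projective resolution $Y_1$. This is the blow-up of a nonzero ideal $J$, and we may assume $J\subseteq\m$. Write $J\cO_{Y_1}=\cO_{Y_1}(-D_1)$. By \cite{CJS20}, there is a sequence $g\colon Y\to Y_1$ of blow-ups in regular centres over $\Supp D_1$ such that $g^*D_1$ has simple normal crossing support. Choose an effective $g$-exceptional divisor $A$ with $-A$ ample over $Y_1$. Then $D=Ng^*D_1+A$ is as in Definition \ref{def:res} for $N\gg0$.

The second statement follows from the first, because $\bR g_*\cO=\cO$ for a projective birational map $g$ of excellent regular schemes \cite[Theorem 1.1]{CR15}.
\end{proof}

By local duality and Grothendieck duality, the map $H^d_\m(R)\to H^d_E(Y,\cO_Y)$ is the Matlis dual of the trace $H^0(Y,\omega_Y)\to\omega_R$. The trace is injective, since it is generically an isomorphism and $\omega_Y$ is torsion-free. Therefore
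\begin{equation}
\label{eq:onto}
H^d_\m(R)\to H^d_E(Y,\cO_Y)\quad\text{is surjective.}
\end{equation}
When $Y$ is regular, the same dualities give
\begin{equation}
\label{eq:dual}
H^i_E(Y,\cO_Y)\cong H^{d-i}(Y,\omega_Y)^\vee .
\end{equation}
So Grauert--Riemenschneider vanishing says that $H^i_E(Y,\cO_Y)=0$ for $i<d$. We also recall Kempf's criterion.

\begin{lemma}
\label{lem:Kempf}
Let $R$ be normal and Cohen--Macaulay, of any residue characteristic, and let $\pi\colon Y\to X$ be a resolution. Then $\cO_X\cong\bR\pi_*\cO_Y$ if and only if $R^i\pi_*\omega_Y=0$ for $i>0$ and the map \eqref{eq:onto} is injective.
\end{lemma}
\begin{proof}
The two conditions say that $\bR\Gamma_\m$ kills the cone of $R\to\bR\Gamma(Y,\cO_Y)$. A bounded complex with finitely generated cohomology that is killed by $\bR\Gamma_\m$ is zero.
\end{proof}

A normal domain $R$ is {\it of klt type} if $(X,\Delta)$ is klt for some effective $\bQ$-divisor $\Delta$. The next result is needed only in dimension four.

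\begin{theorem}[{\cite[Theorem 1.2 and Corollary 1.4]{BKR25}}]
\label{thm:BKR}
Let $R$ be of klt type and of any residue characteristic, with $d\geq2$, and let $\pi\colon Y\to X$ be a projective resolution. Then $R^{d-1}\pi_*\cO_Y=0$. If $d=3$ and $R$ is Cohen--Macaulay, then $\cO_X\cong\bR\pi_*\cO_Y$.
\end{theorem}

Finally we recall what we need about $p$-typical Witt vectors. For any ring $A$, the elements of $W_n(A)$ are the tuples $(a_0,\dots,a_{n-1})$. Give the $l$-th coordinate the weight $p^l$. Then the $l$-th coordinate of a sum or difference is a universal integer polynomial, homogeneous of weight $p^l$. Hence, for a valuation $v$ on a field and a real number $c$, the conditions $v(a_l)\geq p^lc$ define an additive subgroup, and so do the conditions $v(a_l)>p^lc$. Multiplication by a Teichm\"uller element $[z]$ sends $(a_l)_l$ to $(z^{p^l}a_l)_l$.

On any scheme, not necessarily of characteristic $p$, there are functorial exact sequences of Zariski sheaves
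\begin{equation}
\label{eq:V}
0\to W_{n-l}\cO\xrightarrow{V^l}W_n\cO\to W_l\cO\to0 .
\end{equation}
In particular, if $H^i_Z(\cO)=0$ for a closed set $Z$, then $H^i_Z(W_n\cO)=0$ for all $n$. We call this {\it d\'evissage}. For a finitely generated ideal $I\subseteq A$, we write $H^i_I(W_nA)$ for $H^i_{V(I)}(\Spec A,W_n\cO)$. For $n=1$ this is the usual local cohomology, computed by the \v{C}ech complex.

If $K$ is a field of characteristic $p$, then $F(c_l)_l=(c_l^p)_l$ is an injective endomorphism of $W_n(K)$. Serre's map
\begin{equation}
\label{eq:Serre}
\delta_n\colon W_n(K)\to\Omega_{K/\bF_p},\qquad (c_l)_l\mapsto\sum_{l=0}^{n-1}c_l^{\,p^{n-1-l}-1}\,dc_l ,
\end{equation}
is additive, and its kernel is $FW_n(K)$. For finitely generated $K$, see \cite[\S7]{Ser58} and \cite[I.3.11]{Ill79}. The general case follows by a direct limit.

\section{Plus closure and lifting to Witt vectors}

In this section $\pi\colon Y\to X$ is the blow-up of a nonzero ideal $J\subseteq R$. We show that the obstruction to lifting a class in $H^{d-1}_E(Y,\cO_Y)$ to Witt vectors comes from $0^+_{H^d_\m(R)}$. The first lemma is the Rees algebra argument of \cite[Lemma 3.3]{Ma18}, carried out for Witt vectors.

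\begin{lemma}
\label{lem:Rees}
For every $n\geq1$, the kernel of $H^d_\m(W_nR)\to H^d_E(Y,W_n\cO_Y)$ maps to zero in $H^d_\m(W_nR^+)$.
\end{lemma}
\begin{proof}
Let $S=R[Jt]$ and $\n=\m+S_{>0}$, a maximal ideal of height $d+1$. Put $Z=V(\m S)$ and $P=\Spec S\setminus V(S_{>0})$. Since $Z\setminus P=\{\n\}$, we have an exact sequence
\[
H^d_\n(W_nS)\to H^d_Z(\Spec S,W_n\cO)\to H^d_{Z\cap P}(P,W_n\cO).
\]
Let $\xi$ lie in the kernel in question. The map $P\to X$ factors through $Y=\Proj S$, so the pullback of $\xi$ to the middle term restricts to zero on $P$. It is therefore the image of some $\eta\in H^d_\n(W_nS)$. The augmentation $S\to R$ is a retraction of $R\to S$, so it sends $\eta$ to $\xi$.

Choosing a prime of $S^+$ over $S_{>0}$, we extend $S\to R$ to a map $S^+\to R^+$. Thus the map $H^d_\n(W_nS)\to H^d_\m(W_nR^+)$ factors through $H^d_\n(W_nS^+)$. This group is zero, by Theorem \ref{thm:plus} for $S_\n$ and d\'evissage.
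\end{proof}

Taking $n=1$, we recover the known inclusion
\begin{equation}
\label{eq:incl}
\ker\bigl(H^d_\m(R)\to H^d_E(Y,\cO_Y)\bigr)\subseteq 0^+_{H^d_\m(R)} .
\end{equation}

\begin{proposition}
\label{prop:lift}
If equality holds in \eqref{eq:incl}, then $H^{d-1}_E(Y,W_n\cO_Y)\to H^{d-1}_E(Y,\cO_Y)$ is surjective for every $n\geq1$.
\end{proposition}
\begin{proof}
It is enough to show that each map $H^{d-1}_E(Y,W_{n+1}\cO_Y)\to H^{d-1}_E(Y,W_n\cO_Y)$ is surjective. By \eqref{eq:V}, this is equivalent to the injectivity of
\[
V^n\colon H^d_E(Y,\cO_Y)\to H^d_E(Y,W_{n+1}\cO_Y).
\]
Suppose $V^ny=0$, and use \eqref{eq:onto} to lift $y$ to $\xi\in H^d_\m(R)$. By Lemma \ref{lem:Rees}, $V^n\xi$ maps to zero in $H^d_\m(W_{n+1}R^+)$. We have $H^{d-1}_\m(W_nR^+)=0$ by Theorem \ref{thm:plus} and d\'evissage, so $V^n$ is injective on $H^d_\m(R^+)$. Hence $\xi\in0^+_{H^d_\m(R)}$, and the hypothesis gives $y=0$.
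\end{proof}

\section{Kodaira type vanishing and the filtration by pole order}

Let $G$ be a regular integral projective scheme over a field $k$ of characteristic $p$, with function field $K$. Fix a reduced divisor $\Sigma_0$ on $G$. For a $\bQ$-divisor $B=\sum b_PP$, let $\cW_n(B)$ be the following subsheaf of the constant sheaf $W_n(K)$. Its sections over a nonempty open set $T$ are the vectors $(c_l)_l$ such that, for all $l$ and all prime divisors $P$ meeting $T$,
\[
\ord_P(c_l)\geq-p^lb_P,\qquad\text{with strict inequality if }P\subseteq\Sigma_0 .
\]
For $\Sigma_0=0$ these are Tanaka's Witt divisorial sheaves \cite{Tan22}. His vanishing theorems for these sheaves either replace $B$ by a large multiple or allow $p$-power torsion. For $H^1$ neither is necessary, provided the length $n$ is large. The use of \eqref{eq:Serre} in Step 2 below is familiar from the study of quasi-$F$-splittings \cite{KTT}.

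\begin{proposition}
\label{prop:Kodaira}
If $\dim G\geq2$ and $-B$ is ample, then $H^1(G,\cW_n(B))=0$ for all $n\gg0$.
\end{proposition}
\begin{proof}
{\it Step 1: there is $e_0$ such that $H^1(G,\cW_n(p^{e_0}B))=0$ for all $n$.} Choose $N$ such that $NB$ is integral. The sheaf $\cW_1(p^lB)$ is the tensor product of $\cO_G(NB)^{\otimes\lfloor p^l/N\rfloor}$ with one of finitely many line bundles. By Serre duality and Serre vanishing, its $H^1$ is zero for all $l\geq e_0$, say. The sheaf $\cW_n(p^{e_0}B)$ is an iterated extension of the sheaves $\cW_1(p^lB)$ with $e_0\leq l<e_0+n$, so its $H^1$ is zero too.

{\it Step 2: the cokernel of Frobenius.} A vector $c\in W_n(K)$ is a section of $\cW_n(p^eB)$ if and only if $Fc$ is a section of $\cW_n(p^{e+1}B)$. Hence \eqref{eq:Serre} gives, for every $e\geq0$, an exact sequence
\begin{equation}
\label{eq:F}
0\to\cW_n(p^eB)\xrightarrow{F}\cW_n(p^{e+1}B)\xrightarrow{\delta_n}\mathcal{B}_{n,e}\to0,
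\end{equation}
where $\mathcal{B}_{n,e}$ is a subsheaf of the constant sheaf $\Omega_{K/\bF_p}$.

Let $\omega$ be a global section of $\mathcal{B}_{n,e}$ and let $P$ be a prime divisor. Near the generic point of $P$, the form $\omega$ is a sum of terms
\[
c_l^{\,p^{n-1-l}}\,\frac{dc_l}{c_l}\qquad\text{with}\quad\ord_P\bigl(c_l^{\,p^{n-1-l}}\bigr)\geq-p^{n+e}b_P .
\]
The form $dc_l/c_l$ has at most a simple pole along $P$. If $b_P=0$, then each $c_l$ is regular along $P$, and so is $\omega$. Thus, at every point of codimension one, $\omega$ comes from a section of
\[
\Omega_{G/\bF_p}\otimes\cO_G\bigl(\lfloor p^{n+e}B\rfloor+\Sigma\bigr),\qquad\Sigma=\Supp B .
\]

{\it Step 3: $H^0(G,\mathcal{B}_{n,e})=0$ for $n\gg0$ and all $e\geq0$.} The sheaf $\Omega_{G/\bF_p}$ need not be coherent, but it is the direct sum of a coherent sheaf $\cF$ and a free sheaf. To see this, write $G=G_0\times_{k_0}k$ with $k_0$ finitely generated over $\bF_p$. Then $\Omega_{G/\bF_p}$ is the cokernel of
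\[
\Omega_{k_0/\bF_p}\otimes\cO_G\to(\Omega_{G_0/\bF_p}\otimes\cO_G)\oplus(\Omega_{k/\bF_p}\otimes\cO_G).
\]
A complement in $\Omega_{k/\bF_p}$ to the finite-dimensional span of $\Omega_{k_0/\bF_p}$ gives the free summand.

Embed $\cF$ modulo torsion in a finite sum of copies of $\cO_G(H)$, with $H$ an effective divisor. By Step 2 and the normality of $G$, every coordinate of $\omega$ is a global section of $\cO_G(\lfloor p^{n+e}B\rfloor+\Sigma+H)$. Since $-B$ is ample, this divisor has negative degree with respect to a fixed polarization once $n$ is large, whatever $e\geq0$ is. So $\omega=0$.

For such $n$, the sequence \eqref{eq:F} shows that $F^{e_0}$ embeds $H^1(G,\cW_n(B))$ in $H^1(G,\cW_n(p^{e_0}B))$. The latter is zero by Step 1.
\end{proof}

For the rest of this section, $R$ is normal, $d\geq3$, and $\pi\colon Y\to X$ is a log resolution with divisor $D=\sum_{i=1}^m r_iD_i$, where all $r_i\geq1$. Let $\cK$ be the sheaf of rational functions that are regular outside $\Supp D$. We filter $W_n\cK$ by pole order, as in the theory of Swan conductors \cite{Kat89}, letting the poles grow along one component at a time.

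Order the set $\Lambda=\bQ_{>0}\times\{1,\dots,m\}$ lexicographically. For $\lambda=(s,i)$, put $p^l\lambda=(p^ls,i)$. Let $W_{n,\lambda}\subseteq W_n\cK$ be the sheaf of subgroups consisting of the vectors $(a_l)_l$ such that, for all $l$,
\[
\ord_{D_j}(a_l)\geq-p^lsr_j\ \text{ for }j\leq i,\qquad \ord_{D_j}(a_l)>-p^lsr_j\ \text{ for }j>i .
\]
Let $W^-_{n,\lambda}\subseteq W_{n,\lambda}$ be defined by making the inequality strict for $j=i$ as well. We set
\[
\cG_{n,\lambda}=W_{n,\lambda}/W^-_{n,\lambda},\qquad \cL_\lambda=\cG_{1,\lambda}.
\]
The sequence \eqref{eq:V} restricts to exact sequences for the sheaves $W_{n,\lambda}$ and for the sheaves $W^-_{n,\lambda}$. Hence we have exact sequences
\begin{equation}
\label{eq:gr}
0\to\cG_{n-l,\,p^l\lambda}\xrightarrow{V^l}\cG_{n,\lambda}\to\cG_{l,\lambda}\to0 .
\end{equation}
In particular, $\cG_{n,\lambda}$ is an iterated extension of $\cL_\lambda,\cL_{p\lambda},\dots,\cL_{p^{n-1}\lambda}$.

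If $sr_i\notin\bZ$, then $\cL_\lambda=0$. If $sr_i\in\bZ$, then $\cL_\lambda$ is a line bundle on $D_i$:
\begin{equation}
\label{eq:L}
\cL_\lambda=\cO_Y(sD-\Theta_\lambda)|_{D_i},\qquad \Theta_\lambda=\sum_{j\neq i}\theta_jD_j .
\end{equation}
Here $\theta_j$ is determined by $sr_j-\theta_j\in\bZ$, with $\theta_j\in[0,1)$ for $j<i$ and $\theta_j\in(0,1]$ for $j>i$. Because $\Supp D$ has simple normal crossings, a prime divisor of $D_i$ lies on at most one other component $D_j$, and its coefficient in $\Theta_\lambda|_{D_i}$ is then $\theta_j$.

\begin{lemma}
\label{lem:L}
Let $\lambda=(s,i)\in\Lambda$.
\begin{enumerate}
\item $H^0_E(Y,\cL_\lambda)=0$.
\item If $D_i\not\subseteq E$, then $H^1_E(Y,\cL_\lambda)=0$.
\item There are only finitely many $\lambda$ with $H^1_E(Y,\cL_\lambda)\neq0$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume $sr_i\in\bZ$. Write $G=D_i$, $\cL=\cL_\lambda$ and $\Theta=\Theta_\lambda|_G$.

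(1) If $G\not\subseteq E$, a line bundle on $G$ has no sections supported in $E$. If $G\subseteq E$, then $G$ is a projective variety of dimension $d-1$ over $R/\m$. By \eqref{eq:L}, $\cL$ has negative degree on every curve not contained in $\Supp\Theta$, so it has no nonzero sections.

(2) Let $\Gamma_1,\dots,\Gamma_t$ be the prime divisors of $G$ contained in $E$. They are projective varieties of dimension $d-2\geq1$. Since $G$ is regular, $H^1_E(G,\cL)=H^0(G,\cL(*\Gamma)/\cL)$, where $\cL(*\Gamma)$ is the sheaf of sections with arbitrary poles along the $\Gamma_h$.

Suppose $\sigma$ is a nonzero element of this group. Let $n_h\geq0$ be its pole order along $\Gamma_h$, and put $N=\sum n_h\Gamma_h$. Then $N\neq0$, and $\sigma$ induces a nonzero section of $\cL(N)|_{\Gamma_h}$ whenever $n_h\geq1$.

Choose $f\in\m$ that does not vanish identically on $G$. Let $e_h\geq1$ be the order of $f|_G$ along $\Gamma_h$, and let $\vartheta_h\in[0,1]$ be the coefficient of $\Gamma_h$ in $\Theta$. Among the indices with $n_h\geq1$, choose one for which $\rho=(n_h-\vartheta_h)/e_h$ is largest. Then $\rho\geq0$. Hence $\rho e_{h'}\geq n_{h'}-\vartheta_{h'}$ for all $h'$, including those with $n_{h'}=0$. So the $\bQ$-divisor
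\[
\Xi=\rho\dv(f|_G)+\Theta-N
\]
is effective and does not contain $\Gamma_h$. By \eqref{eq:L}, $\cL(N)$ is $\bQ$-linearly equivalent to $sD|_G-\Xi$. It therefore has negative degree on every curve in $\Gamma_h$ not contained in $\Supp\Xi$. Thus $\cL(N)|_{\Gamma_h}$ has no nonzero section, a contradiction.

(3) By (2) we may assume $G\subseteq E$, so that $G$ is a regular projective variety of dimension $d-1\geq2$. The line bundle $\cL$ is the tensor product of $\cO_G(D)^{\otimes\lfloor s\rfloor}$ with one of finitely many line bundles. By Serre duality and Serre vanishing, $H^1(G,\cL)=0$ for $s\gg0$. Only finitely many $s$ with $sr_i\in\bZ$ remain.
\end{proof}

The finitely many exceptions in Lemma \ref{lem:L} disappear on passing to long Witt vectors.

\begin{lemma}
\label{lem:G}
Fix $\lambda_0\in\Lambda$. There is $n_0$ such that $H^1_E(Y,\cG_{n,\lambda})=0$ for all $n\geq n_0$ and all $\lambda>\lambda_0$.
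\end{lemma}
\begin{proof}
If $H^1_E(Y,\cL_{p^l\lambda})=0$ for all $l\geq0$, then $H^1_E(Y,\cG_{n,\lambda})=0$ for all $n$. By Lemma \ref{lem:L}, this covers all but finitely many $\lambda>\lambda_0$. Each remaining $\lambda=(s,i)$ has $D_i\subseteq E$ and $p^lsr_i\in\bZ$ for some $l\geq0$. It suffices to treat one such $\lambda$. Take $l$ minimal. Then $\cG_{l,\lambda}=0$, so \eqref{eq:gr} gives $\cG_{n,\lambda}\cong\cG_{n-l,p^l\lambda}$ for $n>l$. Replacing $\lambda$ by $p^l\lambda$, we may assume that $b=sr_i$ is an integer.

Now $G=D_i$ is a regular projective variety of dimension $\geq2$ over $R/\m$, and its function field $K$ has characteristic $p$. Let $z$ be a uniformizer of the discrete valuation ring $\cO_{Y,G}$. The $\bQ$-divisor $sD-b\dv(z)$ does not contain $G$, so we can set
\[
B=\bigl(sD-b\dv(z)\bigr)|_G,\qquad \Sigma_0=\sum_{j>i}D_j|_G .
\]
Then $-B$ is ample. Multiplying by $[z^b]$ and then applying $W_n(\cO_{Y,G})\to W_n(K)$, we get an additive map from $W_{n,\lambda}$ to the constant sheaf $W_n(K)$ on $G$:
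\[
(a_l)_l\mapsto\bigl((z^{bp^l}a_l)|_G\bigr)_l .
\]
Its kernel is $W^-_{n,\lambda}$. By \eqref{eq:L}, its image in the $l$-th coordinate is $\cO_G(p^lB-\Theta_{p^l\lambda}|_G)$. The divisor here is integral, and the coefficients of $\Theta_{p^l\lambda}|_G$ lie in $(0,1]$ along $\Sigma_0$ and in $[0,1)$ elsewhere. So this sheaf is $\cW_1(p^lB)$. Since the map acts coordinate by coordinate, we conclude that $\cG_{n,\lambda}\cong\cW_n(B)$. Proposition \ref{prop:Kodaira} now applies.
\end{proof}

\section{Main results}

\begin{theorem}[Key Theorem]
\label{thm:key}
Let $R$ be normal of dimension $d\geq3$, and let $\pi\colon Y\to X$ be a log resolution. Then $H^0_E(Y,\cO_Y)=H^1_E(Y,\cO_Y)=0$, and the map
\[
H^2_E(Y,W_n\cO_Y)\to H^2_E(Y,\cO_Y)
\]
is zero for all $n\gg0$.
\end{theorem}
\begin{proof}
The vanishing of $H^0_E$ is clear. Choose a positive rational number $s_0$ with $s_0r_i<1$ for all $i$, and let $\lambda_0=(s_0,m)$. Then $W_{1,\lambda_0}=\cO_Y$, and the projection to the first coordinate factors as
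\begin{equation}
\label{eq:factor}
W_n\cO_Y\subseteq W_{n,\lambda_0}\to\cO_Y .
\end{equation}

The inclusion $j\colon Y\setminus\Supp D\to Y$ is affine, so $\cK=\bR j_*\cO$. Since $E\subseteq\Supp D$, we get $H^q_E(Y,\cK)=0$ for all $q$. By d\'evissage the same holds for $W_n\cK$. Therefore
\begin{equation}
\label{eq:shift}
H^{q+1}_E(Y,W_{n,\lambda_0})\cong H^q_E(Y,W_n\cK/W_{n,\lambda_0}).
\end{equation}

Fix $n$. The sheaves $W_{n,\lambda}$ increase with $\lambda$, and their union is $W_n\cK$. They change only at the indices $\lambda=(s,i)$ with $p^{n-1}sr_i\in\bZ$, where the step is $W^-_{n,\lambda}\subseteq W_{n,\lambda}$. Thus $W_n\cK/W_{n,\lambda_0}$ is an increasing union of finite iterated extensions of sheaves $\cG_{n,\lambda}$ with $\lambda>\lambda_0$. Local cohomology on the Noetherian space $Y$ commutes with this union.

For $n=1$ and $q=0$, Lemma \ref{lem:L}(1) and \eqref{eq:shift} give $H^1_E(Y,\cO_Y)=0$. For $n\gg0$ and $q=1$, Lemma \ref{lem:G} and \eqref{eq:shift} give $H^2_E(Y,W_{n,\lambda_0})=0$. By \eqref{eq:factor}, the map in the theorem factors through this group.
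\end{proof}

The vanishing of $H^1_E(Y,\cO_Y)$ is well known, see \cite{Lip78,BKR25}. The new assertion is the one in degree two. It leads to a criterion for Grauert--Riemenschneider vanishing that needs no Cohen--Macaulay or klt hypothesis.

\begin{theorem}
\label{thm:GR}
Let $R$ be normal of dimension three, and let $\pi\colon Y\to X$ be a resolution. If $0^+_{H^3_\m(R)}$ maps to zero in $H^3_E(Y,\cO_Y)$, then $R^i\pi_*\omega_Y=0$ for all $i>0$.
\end{theorem}
\begin{proof}
By Lemma \ref{lem:res} and \eqref{eq:dual}, neither the hypothesis nor the conclusion depends on the resolution. So we may assume $\pi$ is a log resolution. The hypothesis says that equality holds in \eqref{eq:incl}. The map $H^2_E(Y,W_n\cO_Y)\to H^2_E(Y,\cO_Y)$ is then surjective for all $n$ by Proposition \ref{prop:lift}, and it is zero for $n\gg0$ by Theorem \ref{thm:key}. Hence $H^2_E(Y,\cO_Y)=0$. The lower local cohomology vanishes by Theorem \ref{thm:key}, and we conclude by \eqref{eq:dual}.
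\end{proof}

\begin{theorem}
\label{thm:dim3}
Let $R$ have dimension three. If $R$ is Cohen--Macaulay and $0^+_{H^3_\m(R)}=0$, then $R$ has rational singularities. This applies in each of the following cases:
\begin{enumerate}
\item $R$ is $F$-rational.
\item $R$ is a splinter, e.g., a derived splinter or a pure subring of a regular ring.
\item $R$ satisfies the vanishing conditions for maps of Tor, or for maps of local cohomology.
\end{enumerate}
\end{theorem}
\begin{proof}
In a Cohen--Macaulay local domain with $0^+_{H^d_\m(R)}=0$, every ideal generated by part of a system of parameters is contracted from $R^+$, and hence $R$ is normal. This is shown in the proof of \cite[Corollary 3.2]{Ma18}. Resolutions exist by Lemma \ref{lem:res}; let $\pi$ be any one of them. The map \eqref{eq:onto} is injective by \eqref{eq:incl}, applied to a log resolution dominating $\pi$. Theorem \ref{thm:GR} gives $R^i\pi_*\omega_Y=0$ for $i>0$. So $\cO_X\cong\bR\pi_*\cO_Y$ by Lemma \ref{lem:Kempf}.

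It remains to check the hypotheses in the three cases.

(1) An $F$-rational ring is Cohen--Macaulay, and the tight closure of $0$ in $H^d_\m(R)$ is zero \cite{Smi97}. This tight closure contains $0^+_{H^d_\m(R)}$.

(2) For a splinter, each $H^i_\m(R)\to H^i_\m(R^+)$ is injective, so both hypotheses follow from Theorem \ref{thm:plus}. Suppose that $R\to A$ is pure with $A$ regular, and let $R\to T$ be a module-finite extension. Then $A\to A\otimes_RT$ is finite and surjective on spectra, so it splits by the direct summand theorem \cite{Hoc73,And18}. Hence $R\to T$ is pure, and $R$ is a splinter.

(3) The vanishing conditions for maps of Tor imply that $R$ is a splinter \cite[Corollary 4.5]{Ma18}. Those for maps of local cohomology imply both hypotheses, by \cite[Proposition/Definition 2.2 and Lemma 3.1]{Ma18}.
\end{proof}

We give two consequences. The first applies in every dimension, in particular to all $F$-rational rings and all splinters.

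\begin{corollary}
\label{cor:codim3}
If $R$ is Cohen--Macaulay and $0^+_{H^d_\m(R)}=0$, then $R_P$ has rational singularities for every prime $P$ of height three.
\end{corollary}
\begin{proof}
Suppose first that $p\in P$. Choose $x_1,x_2,x_3\in P$ that form part of a system of parameters. As recalled above, $R/(x_1^t,x_2^t,x_3^t)\to R^+/(x_1^t,x_2^t,x_3^t)R^+$ is injective for all $t$. Localizing at $P$ and taking the direct limit, we see that $H^3_P(R_P)\to H^3_P((R_P)^+)$ is injective. So Theorem \ref{thm:dim3} applies to $R_P$.

Suppose now that $p\notin P$, so that $R_P$ contains $\bQ$. Lemma \ref{lem:res} holds for such rings too, so it is enough to consider one projective resolution of $\Spec R_P$. This is the localization of a blow-up $Y\to X$. By \eqref{eq:incl} and duality, $H^0(Y,\omega_Y)=\omega_R$, and this equality localizes at $P$. Grauert--Riemenschneider vanishing holds for excellent $\bQ$-schemes with dualizing complexes \cite{Mur25}, so we conclude by Lemma \ref{lem:Kempf}.
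\end{proof}

The second concerns deformations of surfaces, and it includes the case $t=p$. The deformation argument in its proof is standard, compare \cite{MS21}.

\begin{corollary}
Let $R$ have dimension three. If $R/tR$ is an $F$-rational ring of characteristic $p$ for some nonzero $t\in\m$, then $R$ has rational singularities.
\end{corollary}
\begin{proof}
The ring $R$ is Cohen--Macaulay. If $0^+_{H^3_\m(R)}$ is nonzero, it contains a nonzero element killed by $t$. This element is the image of some $\eta\in H^2_\m(R/tR)$ under the connecting map. The connecting map $H^2_\m(R^+/tR^+)\to H^3_\m(R^+)$ is injective by Theorem \ref{thm:plus}. So $\eta$ maps to zero in $H^2_\m(R^+/tR^+)$, and hence in $H^2_\m((R/tR)^+)$. As $R/tR$ is $F$-rational, $\eta=0$, a contradiction. Now apply Theorem \ref{thm:dim3}.
\end{proof}

We turn to dimension four. Here the classes lift to Witt vectors for a different reason: the group containing the obstruction is zero.

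\begin{proposition}
\label{prop:H2}
Let $R$ be normal with $\depth R\geq4$, and let $\pi\colon Y\to X$ be a log resolution. Suppose that $R^1\pi_*\cO_Y$ and $R^2\pi_*\cO_Y$ are supported at $\m$, and that $R^3\pi_*\cO_Y=0$. Then $R^1\pi_*\cO_Y=R^2\pi_*\cO_Y=0$.
\end{proposition}
\begin{proof}
For $q=1,2$, the Leray spectral sequence gives
\[
H^q(Y\setminus E,\cO_Y)\cong H^q(X\setminus\{\m\},\cO_X)\cong H^{q+1}_\m(R)=0 .
\]
Since $H^1_E(Y,\cO_Y)=0$, the case $q=1$ gives $H^1(Y,\cO_Y)=0$. By d\'evissage, $H^2(Y\setminus E,W_n\cO_Y)=0$ and $H^3(Y,W_{n-1}\cO_Y)=0$ for all $n$. Hence both maps in
\[
H^2_E(Y,W_n\cO_Y)\to H^2(Y,W_n\cO_Y)\to H^2(Y,\cO_Y)
\]
are surjective. Their composite factors through the map of Theorem \ref{thm:key}, which is zero for $n\gg0$. So $H^2(Y,\cO_Y)=0$.
\end{proof}

\begin{theorem}
\label{thm:dim4}
Let $R$ be Cohen--Macaulay of klt type and of dimension four, and let $\pi\colon Y\to X$ be a log resolution. Then $R^i\pi_*\cO_Y=R^i\pi_*\omega_Y=0$ for all $i>0$. This applies to $F$-finite strongly $F$-regular rings and to $\bQ$-Gorenstein splinters.
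\end{theorem}
\begin{proof}
We apply Theorem \ref{thm:BKR} to $R$ and to its localizations. It shows that $R^3\pi_*\cO_Y=0$ and that all higher direct images of $\cO_Y$ are supported at $\m$. Proposition \ref{prop:H2} gives $R^1\pi_*\cO_Y=R^2\pi_*\cO_Y=0$. The fibres of $\pi$ have dimension at most three, so $\cO_X\cong\bR\pi_*\cO_Y$. The statement about $\omega_Y$ follows from Lemma \ref{lem:Kempf}.

An $F$-finite strongly $F$-regular ring is Cohen--Macaulay, and it is of klt type by \cite{SS10,HaW02}. A $\bQ$-Gorenstein splinter of residue characteristic $p$ is Cohen--Macaulay by Theorem \ref{thm:plus}, and it is klt by \cite[Proposition 6.10]{BMP}.
\end{proof}

\begin{remark}
For a variety over a perfect field, the sheaves $R^i\pi_*\cO_Y$ do not depend on the resolution \cite{CR11}. So if a Cohen--Macaulay fourfold of klt type has one resolution that is a log resolution over each singular closed point, then the conclusion of Theorem \ref{thm:dim4} holds for all of its resolutions.
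\end{remark}

\begin{remark}
The Cohen--Macaulay hypothesis cannot be removed from Theorem \ref{thm:dim4}, as one sees from the product of a line with a klt threefold on which Grauert--Riemenschneider vanishing fails \cite{Tot24}. The restrictions on the dimension come from Proposition \ref{prop:Kodaira}. There the kernel of Frobenius on $H^1$ is controlled by global sections of twisted differential forms, which negativity excludes. We have no substitute for this step in higher cohomological degree.
\end{remark}

\end{document}
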